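\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\BB{{\mathbb B}}
\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\NN{{\mathbb N}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\cH{{\mathcal H}}
\def\one{{\mathbf 1}}
\def\re{\operatorname{Re}}
\def\supp{\operatorname{supp}}

\begin{document}

\title[The Levi problem in separable Banach spaces]
{A counterexample to the Levi problem \\ in a separable Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable, uniformly convex Banach space containing a
proper pseudoconvex subdomain on which every holomorphic function is
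the restriction of an entire function. The same space contains a
bounded pseudoconvex domain that is not a domain of holomorphy. Thus
the Levi problem for separable Banach spaces has a negative answer.
In Hilbert space we construct a bounded, smooth, uniformly strongly
pseudoconvex domain whose bounded holomorphic functions all extend
across one boundary point. Hence the holomorphic peak functions that
Kim and Ma avoid in their characterization of the Hilbert ball need
not exist at strongly pseudoconvex points.
\end{abstract}

\subjclass[2020]{Primary: 46G20; Secondary: 32E40, 32T15, 46B28}

\maketitle

\section{Introduction}

The main purpose of this article is to prove the following theorem,
which answers the Levi problem for separable Banach spaces in the
negative.

\begin{theorem} \label{T:main}
There are a separable, uniformly convex complex Banach space $Y$ and
a continuous plurisubharmonic function $u:Y\to\RR$ with $u(0)=0$ such
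that the pseudoconvex domains
\begin{align*}
\Omega&=\{(y,\zeta)\in Y\times\CC : |\zeta|<e^{-u(y)}\},\\
\Omega'&=\{(y,\zeta)\in\Omega : \|y\|<2,\ |\zeta|<3\}
\end{align*}
have the following properties.
\begin{itemize}
\item[(a)] Every holomorphic function on $\Omega$ extends to an entire
function on $Y\times\CC$.
\item[(b)] Every holomorphic function on the bounded domain $\Omega'$
extends holomorphically to a fixed neighborhood of the boundary point
$(0,1)$.
\end{itemize}
In particular, neither domain is a domain of holomorphy.
\end{theorem}

This cannot happen in a separable Hilbert space $\cH$. Our second
theorem shows that it does happen there for bounded functions, even
on strongly pseudoconvex domains. Throughout, $\cH$ has infinite
dimension and $\BB$ is its open unit ball. The other terms are
defined in Section 2.

\begin{theorem} \label{T:hilbert}
For every integer $k\ge2$ there are a bounded domain
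$D=\{\rho<0\}$ in $\cH$, a point $p\in\partial D$ and a constant
$c>0$ with the following properties.
\begin{itemize}
\item[(a)] The function $\rho$ is $C^\infty$ on $\cH$, and its
derivatives of order at most $k$ are bounded on bounded sets.
Moreover $\|d\rho\|\ge c$ on $\partial D$, and
$\partial\bar\partial\rho(a;\eta,\eta)\ge c\|\eta\|^2$ for all
$a\in\overline D$ and $\eta\in\cH$.
\item[(b)] There is a neighborhood $W$ of $p$ with
$D\cap W=\BB\cap W$ such that every bounded holomorphic function on
$D$ extends holomorphically to $D\cup W$, with the same supremum
norm.
\item[(c)] There is no holomorphic peak function for $D$ at $p$, and
the squeezing function of $D$ tends to $0$ at $p$.
\end{itemize}
\end{theorem}

Our starting point is the theorem of Wong [WON] and Rosay [ROS],
which characterizes the ball by an automorphism orbit accumulating at
a strongly pseudoconvex point. Kim and Krantz [KIK] carried it over
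to bounded convex domains in $\cH$, where holomorphic peak functions
are available. Byun, Gaussier and Kim [BGK] removed boundedness, and
Kim and Ma [KMA] removed convexity. The last two papers localize with
plurisubharmonic peak functions, and Kim and Ma comment that these
appear to be the stronger tool. Behind that comment lies a basic
question: does plurisubharmonicity still produce holomorphic
functions in infinite dimensions?

The classical form of this question is the Levi problem, which asks
whether every pseudoconvex domain is a domain of holomorphy. In
$\CC^n$ it was solved by Oka, Bremermann and Norguet. In the early
1970s the positive answer was extended to separable Hilbert spaces by
Gruman [GRU], to Banach spaces with a basis by Gruman and Kiselman
[GRK], and to separable Banach spaces with the bounded approximation
property by Noverraz [NOV]. In 1974 Josefson [JOS] gave a
counterexample in the nonseparable space $c_0(A)$, with $A$
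uncountable. The books [MUJ] and [DIN] give accounts of this theory.
The case of general separable Banach spaces has, as far as we know,
remained open since then, and Theorem \ref{T:main} settles it.

As for bounded functions, Sibony [SIB] found in 1975 a pseudoconvex
Hartogs domain in $\CC^2$ whose bounded holomorphic functions all
extend to a larger domain. We follow him in using Hartogs series. A
bounded strongly pseudoconvex domain in $\CC^n$ cannot behave in this
way. It has a peak function at every boundary point, and its
squeezing function tends to $1$ at the boundary [DGZ]. In $\cH$, Chu,
Kim and Kim [CKK] proved that the squeezing function has a positive
lower bound under a uniform form of strong convexity. Theorem
\ref{T:hilbert} shows that uniform strong pseudoconvexity is not
enough.

To prove Theorem \ref{T:main} we construct a compactly supported
probability measure which reproduces the value at the origin of every
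polynomial, although a certain plurisubharmonic function is $0$ at
the origin and $-1$ on the support. The main step is a kernel on an
infinite torus which equals $1$ on the diagonal and is, in each
variable separately, a limit of analytic martingales starting at $0$.
The new device is to let the complex structure at each scale record
the past of the next finer scale. We then average such kernels over
the branches of a tree in an $L^{4/3}$ norm. This makes the value on
the diagonal invisible to scalar polynomials, but not to
plurisubharmonic functions.

Several ingredients have earlier sources. The connection between the
diagonal of a kernel and the approximation property is due to
Grothendieck [GRO]. Passing a trace from each scale to the next is
the scheme of Enflo [ENF] and Davie [DAV]. Half-spaces of characters
and the corresponding martingales come from Helson and Lowdenslager
[HEL] and Garling [GAR]. Our comparison of two sample paths was
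suggested by Tsirelson's coupling arguments [TSI]. We use none of the
results of these papers in the proofs of the two theorems.

The terminology comes first. Section 3 constructs the kernel, and
Section 4 constructs the Banach space and proves Theorem
\ref{T:main}. Section 5, which is independent of Sections 3 and 4,
proves Theorem \ref{T:hilbert}.

\section{Terminology}

All Banach spaces are complex. A {\it domain} is a connected open
set. A function is {\it holomorphic} if it is complex Fr\'echet
differentiable, and a {\it polynomial} is a continuous,
scalar-valued, holomorphic polynomial. A holomorphic function is
locally bounded, so it is bounded on some uniform neighborhood of
each compact subset of its domain. If it is holomorphic on a ball, of
finite or infinite radius, then its Taylor series at the center
converges uniformly on compact subsets of that ball. See [MUJ].

A continuous real function is {\it plurisubharmonic} if it is
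subharmonic on complex lines. A domain is {\it pseudoconvex} if its
intersections with all finite dimensional subspaces are pseudoconvex.
This holds for any domain of the form $\{f<0\}$, with $f$ continuous
and plurisubharmonic on the whole space, and so it holds for $\Omega$
and $\Omega'$. The {\it Levi form} of a $C^2$ function $f$ is
$$
\partial\bar\partial f(a;\eta,\eta)=
\frac{\partial^2}{\partial\zeta\,\partial\bar\zeta}
f(a+\zeta\eta)\Big|_{\zeta=0}.
$$

Let $D\subset\cH$ be a bounded domain. A {\it holomorphic peak
function} at $p\in\partial D$ is in particular a holomorphic function
$F$ on $D$ with $|F|<1$ and $F(a)\to1$ as $a\to p$. We use only this
property. The {\it squeezing function} of $D$ at $a$ is the supremum
of those $s$ for which there is a biholomorphism $f$ of $D$ onto a
domain with $f(a)=0$ and $s\BB\subset f(D)\subset\BB$.

We call a Borel probability measure $\mu$ on a Banach space a {\it
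mean value measure} if it has compact support and
$\int P\,d\mu=P(0)$ for every polynomial $P$. This class is closed
under convolution and under bounded linear maps. By Taylor expansion,
\begin{equation} \label{eq:mean}
h(a)=\int h(a+x)\,d\mu(x)
\end{equation}
whenever $h$ is holomorphic on a ball centered at $a$ that contains
$a+\supp\mu$.

To obtain uniform convexity we interpolate with a Euclidean norm, as
in Pisier [PIS]. Let $\|\cdot\|_0$ and $\|\cdot\|_1$ be norms on a
finite dimensional space, and let $\|\cdot\|_\theta$ be the complex
interpolation norm, $0<\theta<1$. We use the following standard
facts; see [BEL, Chapters 4 and 5].
\begin{itemize}
\item[(I1)] $\|x\|_\theta\le\|x\|_0^{1-\theta}\|x\|_1^\theta$.
\item[(I2)] A bilinear form with norms $C_0$ and $C_1$ at the
endpoints has norm at most $C_0^{1-\theta}C_1^\theta$ for
$\|\cdot\|_\theta$.
\item[(I3)] If $\|\cdot\|_1$ is Euclidean and $q=2/\theta$, then
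$\|x+y\|_\theta^q+\|x-y\|_\theta^q\le2^q$ whenever
$\|x\|_\theta,\|y\|_\theta\le1$.
\end{itemize}
The last fact follows by interpolating the map
$(x,y)\mapsto(x+y,x-y)$. At the first endpoint it has norm $1$ from
the $\ell^1$ sum to the $\ell^\infty$ sum, and at the second it has
norm $\sqrt2$ on the $\ell^2$ sum.

We also use Day's theorem [DAY]: for $1<r<\infty$, an $\ell^r$ sum of
uniformly convex spaces with a common modulus of convexity is
uniformly convex, and so is an $L^r$ space with values in a uniformly
convex space. Uniform convexity passes to subspaces and quotients.

\section{A Kernel on an Infinite Torus}

\subsection{Half-spaces of characters}
For $z\in\TT^n$ and $\gamma\in\ZZ^n$ we write
$z^\gamma=\prod z_i^{\gamma_i}$ and $|\gamma|=\sum|\gamma_i|$. A
half-space of $\ZZ^n$ specifies which characters of $\TT^n$ count as
holomorphic. We need many half-spaces, any two of which disagree on a
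short character.

\begin{lemma} \label{L:half}
Let $d\ge1$. To each word $\lambda\in\{0,1\}^{d^2}$ one can assign a
set $\Gamma(\lambda)\subset\ZZ^{2d}\setminus\{0\}$, closed under
addition, and elements $\gamma_k(\lambda)\in\Gamma(\lambda)$ for
$1\le k\le d^2$, such that $|\gamma_k(\lambda)|\le2d$ and
$$
\gamma_k(\lambda')=-\gamma_k(\lambda)
$$
whenever $k$ is the first place at which $\lambda$ and $\lambda'$
differ.
\end{lemma}

\begin{proof}
Index the places by pairs $(j,i)\in\{1,\dots,d\}^2$ in lexicographic
order. Let $\alpha_1,\dots,\alpha_d,\beta_1,\dots,\beta_d$ be the
standard basis of $\ZZ^{2d}$. Define a homomorphism
$\ell_\lambda:\ZZ^{2d}\to\RR$ by
$$
\ell_\lambda(\alpha_i)=2^{-i},\qquad
\ell_\lambda(\beta_j)=\sum_{i=1}^d\lambda_{ji}2^{-i}+2^{-d-1},
$$
and put $\Gamma(\lambda)=\{\ell_\lambda>0\}$. For
$g=\beta_j-\alpha_i-\sum_{i'<i}\lambda_{ji'}\alpha_{i'}$ we have
$$
\ell_\lambda(g)=(\lambda_{ji}-1)2^{-i}
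+\sum_{i'>i}\lambda_{ji'}2^{-i'}+2^{-d-1}.
$$
This is positive if $\lambda_{ji}=1$ and negative if
$\lambda_{ji}=0$. Since $g$ depends only on the letters before the
place $(j,i)$, we may take
$\gamma_{(j,i)}(\lambda)=(2\lambda_{ji}-1)g$.
\end{proof}

\subsection{Sites and labels}
A {\it vertex} is a finite binary word $v$, possibly empty. Its
length is $|v|$, and its {\it children} $v0$ and $v1$ are {\it
siblings} of each other. A {\it branch} is an element $b$ of
$I=\{0,1\}^\NN$, which carries the uniform product probability $db$.
We write $v\preceq w$ or $v\preceq b$ when $v$ is an initial segment
of $w$ or of $b$. For $l\ge0$ put
$$
d_l=8^{l+4},\qquad J_l=\{j4^{-l}:1\le j\le4^l\}.
$$
A {\it site} is a pair $s=(v,t)$ with $t\in J_{|v|}$. Its {\it level}
is $|v|$ and its {\it time} is $t$. There are $8^l$ sites of level
$l$. Our probability space is
$$
\Theta=\prod_{s=(v,t)}\TT^{2d_{|v|}},
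$$
with points $\omega=(\omega_s)$ and Haar probability $d\omega$.

At a site of level $l$, divide each circle into $d_l^2$ equal
half-open arcs. This divides the torus $\TT^{2d_l}$ into
$d_l^{4d_l}$ {\it cells} of equal measure.

Let $s=(v,t)$ have level $l$. Consider the list of the cells
containing $\omega_{(w,t')}$, where $w$ runs over both children of
$v$, and $t'\in J_{l+1}$ satisfies $t'<t$. The binary logarithm of
the number of possible lists is at most
$$
2\cdot4^{l+1}\cdot4d_{l+1}\log_2d_{l+1}
=768\,(l+5)\,4^l d_l\le d_l^2 .
$$
So we can fix an injection of the set of lists into
$\{0,1\}^{d_l^2}$. The image of the list of $\omega$ is the {\it
label} $\lambda_s(\omega)$. It depends only on coordinates of level
$l+1$ and of time strictly less than $t$. We write
$\Gamma_s(\omega)=\Gamma(\lambda_s(\omega))$.

For $\omega,\omega'\in\Theta$ let $\lambda=\lambda_s(\omega)$ and
$\lambda'=\lambda_s(\omega')$. If $\lambda=\lambda'$, put
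$\kappa_s(\omega,\omega')=0$. Otherwise let $k$ be the first place at
which they differ, and put
$$
\kappa_s(\omega,\omega')=
\omega_s^{\gamma_k(\lambda)}\,(\omega'_s)^{\gamma_k(\lambda')}.
$$
The two exponents are opposite. Therefore, if $\lambda\ne\lambda'$
and $\omega_s,\omega'_s$ lie in the same cell, then
\begin{equation} \label{eq:kappa}
|\kappa_s(\omega,\omega')-1|\le2d_l\cdot\frac{2\pi}{d_l^2}\le4^{-l}.
\end{equation}

\subsection{The telescoping sum}
We say that $\omega$ and $\omega'$ {\it disagree} at $s$ if
$\omega_s$ and $\omega'_s$ lie in different cells. For a vertex $v$,
let $T_v(\omega,\omega')$ be the least $t$ such that they disagree at
some site $(v',t)$ with $v'\preceq v$. Put $T_v=1$ if there is no
such site. Then $T_v\in J_{|v|}$. For $0<t\le1$, the inequality
$T_v\ge t$ says exactly that there is no such disagreement at a time
strictly less than $t$.

Let $w$ be a child of $v$, and let $l=|v|$. Then $T_w\le T_v$. Define
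functions on $\Theta\times\Theta$ by
$$
a_w=4^{-l}\sum_{t\in J_l}\one[T_w<t\le T_v]\,\kappa_{(v,t)},
\qquad e_w=a_w+T_w-T_v .
$$
For the empty word put $e_\emptyset=T_\emptyset$.

\begin{lemma} \label{L:e}
The following hold for every vertex $w$.
\begin{itemize}
\item[(a)] $|e_w|\le16\cdot4^{-|w|}$ everywhere on
$\Theta\times\Theta$.
\item[(b)] There are a Borel map $\phi_w$ from $\Theta$ into the
closed unit ball of a finite dimensional complex Euclidean space, and
a symmetric complex bilinear form $B_w$ of norm at most $d_{|w|}^2$
on that space, such that
$$
e_w(\omega,\omega')=B_w(\phi_w(\omega),\phi_w(\omega')).
$$
The map $\phi_w$ depends only on the coordinates $\omega_{(v',t)}$
for which $v'\preceq w$ or $v'$ is the sibling of $w$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $J_0=\{1\}$, we have $e_\emptyset=1$, and both assertions are
clear in that case. Let $w$ be a child of $v$, and let $l=|v|$.

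(a) Fix $\omega,\omega'$, and let $t_1<\dots<t_r$ be the points of
$J_l$ in $(T_w,T_v]$. Then $r\le4^l$ and
$$
|r4^{-l}-(T_v-T_w)|\le4^{-l}.
$$
If $r=0$, then $a_w=0$ and we are done. Suppose that $r\ge1$. Then
$T_w<T_v$, so $\omega$ and $\omega'$ disagree at the site $(w,T_w)$.
Their labels therefore differ at each of the sites $(v,t_j)$. For
$j<r$ we have $t_j<T_v$, so they do not disagree at $(v,t_j)$, and
\eqref{eq:kappa} applies. For $j=r$ we use $|\kappa_{(v,t_r)}-1|\le2$.
Thus
$$
|a_w-r4^{-l}|\le4^{-l}\big((r-1)4^{-l}+2\big)\le3\cdot4^{-l},
$$
and $|e_w|\le4\cdot4^{-l}=16\cdot4^{-|w|}$.

(b) Call a kernel {\it simple} if it has the form
$f(\omega)f(\omega')\one[\pi(\omega)=\pi(\omega')]$, where $|f|\le1$,
the map $\pi$ takes finitely many values, and both are Borel
functions of the coordinates allowed in (b). A product of simple
kernels is simple. The kernels $\one[T_v\ge t]$ and $\one[T_w\ge t]$
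are simple, and their difference is $\one[T_w<t\le T_v]$. Also
$T_v=4^{-l}\sum_{t\in J_l}\one[T_v\ge t]$ is a convex combination of
simple kernels, and likewise so is $T_w$.

For $s=(v,t)$ let $f_k(\omega)=\omega_s^{\gamma_k(\lambda_s(\omega))}$,
and let $\pi_k(\omega)$ consist of the first $k$ letters of
$\lambda_s(\omega)$. Then $\kappa_s(\omega,\omega')$ equals
$$
\sum_{k=1}^{d_l^2}f_k(\omega)f_k(\omega')
\big(\one[\pi_{k-1}(\omega)=\pi_{k-1}(\omega')]
-\one[\pi_k(\omega)=\pi_k(\omega')]\big).
$$
It follows that $e_w$ is a finite linear combination of simple
kernels, with real coefficients $c_i$ such that
$\Lambda=\sum|c_i|\le4d_l^2+2\le d_{l+1}^2$.

A simple kernel equals $\sum_\alpha g_\alpha(\omega)g_\alpha(\omega')$,
where $g_\alpha=f\,\one[\pi=\alpha]$ and
$\sum_\alpha|g_\alpha|^2\le1$. Denote these functions for the $i$th
kernel by $g_{i\alpha}$. We may then take
$$
\phi_w=\big(\sqrt{|c_i|/\Lambda}\;g_{i\alpha}\big)_{i,\alpha},\qquad
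B_w(x,y)=\Lambda\sum_{i,\alpha}\operatorname{sgn}(c_i)\,
x_{i\alpha}y_{i\alpha}. \qedhere
$$
\end{proof}

For each branch $b$ we now define
$$
G_b=\sum_{w\preceq b}e_w .
$$
The series converges uniformly by Lemma \ref{L:e}(a).

The analyticity of $G_b$ will be expressed by orthogonality. By a
{\it test function} we mean either the constant $1$ or a function
$f(\omega)\,\omega_s^{-\gamma}$, where $s=(v,t)$ is a site,
$\gamma\ne0$, and $f$ is a bounded Borel function such that
\begin{itemize}
\item[(T1)] $f$ depends only on coordinates other than $\omega_s$
whose time is at most $t$;
\item[(T2)] $f(\omega)=0$ whenever $\gamma\in\Gamma_s(\omega)$.
\end{itemize}

\begin{lemma} \label{L:G}
For every branch $b$, every $\omega'\in\Theta$ and every test
function $g$,
$$
G_b(\omega',\omega')=1,\qquad
\int_\Theta G_b(\omega,\omega')\,g(\omega)\,d\omega=0 .
$$
\end{lemma}

\begin{proof}
On the diagonal every $T_v$ equals $1$ and every $a_w$ vanishes. This
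gives the first identity.

Let $w_n$ be the initial segment of $b$ of length $n$. The partial
sums of $G_b$ are
$$
\sum_{j=0}^n e_{w_j}=T_{w_n}+\sum_{j=1}^n a_{w_j}.
$$
We have $T_{w_n}=4^{-n}$ whenever $\omega$ and $\omega'$ disagree at
the site $(w_n,4^{-n})$. Hence
$$
0\le\int T_{w_n}(\omega,\omega')\,d\omega
\le4^{-n}+d_n^{-4d_n}\longrightarrow0 .
$$
It remains to show that $\int a_w(\omega,\omega')g(\omega)\,d\omega=0$
for each $w\ne\emptyset$.

For fixed $\omega'$, the function $a_w(\cdot,\omega')$ is a finite
sum of terms $f'(\omega)\,\omega_{s'}^{\gamma'}$. Here $s'$ is a site
of some time $t'$ and $\gamma'\ne0$. The bounded function $f'$
depends only on coordinates of time strictly less than $t'$, and it
vanishes unless $\gamma'\in\Gamma_{s'}(\omega)$. Such a term has
integral zero, which disposes of $g=1$. For
$g=f\,\omega_s^{-\gamma}$, with $s$ of time $t$, consider
$$
\int f(\omega)f'(\omega)\,\omega_s^{-\gamma}\,
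\omega_{s'}^{\gamma'}\,d\omega .
$$
If $t'>t$, integration in $\omega_{s'}$ gives zero. If $t'\le t$ and
$s'\ne s$, integration in $\omega_s$ gives zero. The same is true if
$s'=s$ and $\gamma'\ne\gamma$. Finally, if $s'=s$ and
$\gamma'=\gamma$, then $ff'=0$ by (T2).
\end{proof}

\section{The Banach Space and its Mean Value Measure}

\subsection{Construction of the space}
Let $E_w$ be the linear span of $\phi_w(\Theta)$. It carries the
Euclidean norm $\|\cdot\|_1$, and also the norm $\|\cdot\|_0$ whose
unit ball is the closed absolutely convex hull of $\phi_w(\Theta)$.
By Lemma \ref{L:e}(a), the form $B_w$ has norm at most
$16\cdot4^{-|w|}$ for $\|\cdot\|_0$. Give $E_w$ the interpolation
norm with $\theta=1/20$. By (I1), $\|\phi_w(\omega)\|\le1$. By (I2),
with $n=|w|$,
$$
\|B_w\|\le(16\cdot4^{-n})^{19/20}(64^{n+4})^{1/20}
=C\,4^{-4n/5}\le C\,3^{-n}.
$$
Here and in the rest of this section, $C$ denotes various absolute
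constants.

Let $R$ be the $\ell^2$ sum of the spaces $E_w$ over all vertices.
Then
$$
B(x,y)=\sum_w3^{|w|}B_w(x_w,y_w)
$$
is a bounded symmetric bilinear form on $R$. Let
$Z=L^{4/3}(I;R)$. This space is separable, and it is uniformly convex
by (I3) and Day's theorem. For $x,y\in Z$ define a measurable
function on $I$, up to null sets, by $[x,y](b)=B(x(b),y(b))$. The
Cauchy--Schwarz inequality gives
\begin{equation} \label{eq:bracket}
\int_I|[x,y]|^{2/3}\,db\le C\,\|x\|^{2/3}\|y\|^{2/3}.
\end{equation}
The exponent is less than $1$, so \eqref{eq:bracket} does not allow
one to integrate $[x,x]$ and obtain a scalar polynomial. This point
is essential.

Define $\Phi:\Theta\to Z$ by
$$
\Phi(\omega)(b)=\sum_{w\preceq b}3^{-|w|/2}\phi_w(\omega),
$$
where $\phi_w(\omega)$ is placed in the summand $E_w$ of $R$. Then
$\|\Phi\|\le\sqrt{3/2}$. The sums over $|w|\le n$ are bounded Borel
maps into finite dimensional subspaces of $Z$. They depend only on
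coordinates of level at most $n$, and they converge uniformly to
$\Phi$. In particular, $\Phi$ is a Borel map with relatively compact
range. By construction,
\begin{equation} \label{eq:gram}
[\Phi(\omega),\Phi(\omega')](b)=G_b(\omega,\omega').
\end{equation}

Let $Z_0$ be the closed linear span of $\Phi(\Theta)$, and let
$$
Z_1=\{x\in Z_0:[x,y]=0\text{ for every }y\in Z_0\}.
$$
This subspace is closed by \eqref{eq:bracket}. Put
$$
X=Z_0/Z_1,
$$
and let $M:\Theta\to X$ be $\Phi$ followed by the quotient map. The
space $X$ is separable and uniformly convex. The bracket descends to
$X$ and still satisfies \eqref{eq:bracket}.

\begin{lemma} \label{L:M}
The map $M$ has the following properties.
\begin{itemize}
\item[(a)] $[M(\omega),M(\omega)]=1$ for every $\omega$.
\item[(b)] $\int gM\,d\omega=0$ in $X$ for every test function $g$.
\item[(c)] Changing one coordinate $\omega_s$ of level $n\ge1$
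changes $M(\omega)$ by a vector of norm at most $\epsilon_n$, where
$8^n\epsilon_n^2\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:gram} and Lemma \ref{L:G}.

For (b), let $x=\int g\Phi\,d\omega\in Z_0$. Termwise integration and
Lemma \ref{L:G} give
$$
[x,\Phi(\omega')](b)=\int g(\omega)G_b(\omega,\omega')\,d\omega=0
$$
for every $\omega'$. By linearity and \eqref{eq:bracket}, it follows
that $x\in Z_1$.

For (c), let $s=(v,t)$ with $|v|=n$, and let $v^-$ be the parent of
$v$. By Lemma \ref{L:e}(b), the coordinate $\omega_s$ can affect
$\phi_w$ only if $|w|\ge n$ and $v^-\preceq w$. So the change in
$\Phi(\omega)$ is supported on the set $\{b:v^-\preceq b\}$, which
has measure $2^{1-n}$. At each point of this set its norm is at most
$2(\sum_{l\ge n}3^{-l})^{1/2}=\sqrt6\cdot3^{-n/2}$. We may therefore
take $\epsilon_n=\sqrt6\cdot3^{-n/2}\,2^{3(1-n)/4}$. Then
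$8^n\epsilon_n^2=C(8/\sqrt{72})^n\to0$.
\end{proof}

\subsection{The mean value property}
Let $\mu$ be the distribution of $M$, and let $K=\supp\mu$. The set
$K$ is compact, and $\|x\|\le\sqrt{3/2}$ on $K$. By Lemma
\ref{L:M}(a) and \eqref{eq:bracket},
\begin{equation} \label{eq:one}
[x,x]=1\qquad(x\in K).
\end{equation}

\begin{proposition} \label{P:mean}
The measure $\mu$ is a mean value measure on $X$.
\end{proposition}

\begin{proof}
Let $P$ be a polynomial on $X$. Its first and second derivatives are
bounded on bounded sets. Fix $n\ge1$, and list the sites of level at
most $n$ as $s_1,\dots,s_L$, in order of nondecreasing time. Put
$$
M_j=\EE(M\mid\omega_{s_1},\dots,\omega_{s_j}),\qquad
\Delta_j=M_j-M_{j-1},
$$
where conditional expectation means integration over the remaining
coordinates. Lemma \ref{L:M}(b) with $g=1$ gives $M_0=0$. We compare
$\EE P(M_j)$ with $\EE P(M_{j-1})$.

Suppose first that $s=s_j$ has level less than $n$. The label
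$\lambda_s$ depends only on sites of level at most $n$ and of earlier
time. So $\Gamma_s$ is determined by
$\omega_{s_1},\dots,\omega_{s_{j-1}}$. Fix these coordinates, and
regard $\Delta_j$ as a bounded $X$-valued function of $\omega_s$. Its
mean is zero, and its Fourier coefficient at $\gamma\ne0$ is
$$
\EE(M\,\omega_s^{-\gamma}\mid\omega_{s_1},\dots,\omega_{s_{j-1}}).
$$
By Lemma \ref{L:M}(b), this vanishes almost everywhere on the event
$\gamma\notin\Gamma_s$. Thus, for almost every choice of the fixed
coordinates, the spectrum of $\Delta_j$ lies in $\Gamma_s$.

Let $\Delta$ be any Fej\'er mean of $\Delta_j$. Expand $P$ at
$M_{j-1}$. Since $\Gamma_s$ is closed under addition,
$P(M_{j-1}+\Delta)-P(M_{j-1})$ is a trigonometric polynomial with
spectrum in $\Gamma_s$. Its mean is zero, because $0\notin\Gamma_s$.
The Fej\'er means are uniformly bounded and converge to $\Delta_j$ in
$L^1$. Consequently
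$$
\EE P(M_j)=\EE P(M_{j-1}).
$$

Suppose next that $s_j$ has level $n$. The coordinates are
independent, so Lemma \ref{L:M}(c) gives $\|\Delta_j\|\le\epsilon_n$.
The linear term $dP(M_{j-1};\Delta_j)$ has expectation zero. By
Taylor's formula,
$$
|\EE P(M_j)-\EE P(M_{j-1})|\le C_P\,\epsilon_n^2 ,
$$
with $C_P$ depending only on $P$.

There are $8^n$ sites of level $n$. Summing over $j$, we obtain
$$
|\EE P(M_L)-P(0)|\le C_P\,8^n\epsilon_n^2 .
$$
Now let $n\to\infty$. The right side tends to zero. Also $M_L\to M$
uniformly, since $M$ is a uniform limit of maps depending only on the
coordinates of level at most $n$. Hence $\EE P(M)=P(0)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
The function $\sigma(z)=\max\{\log|1-z|,-1\}$ is subharmonic on
$\CC$. It satisfies $\sigma(0)=0$, $\sigma(1)=-1$ and
$$
|\sigma(z)-\sigma(z')|\le\log(1+e|z-z'|)\le C|z-z'|^{2/3}.
$$
For $x\in X$ put
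$$
u_0(x)=\int_I\sigma\big([x,x](b)\big)\,db .
$$
Since $[x,x]-[x',x']=[x-x',x+x']$, the estimate \eqref{eq:bracket}
shows that the integral converges and that
\begin{equation} \label{eq:holder}
|u_0(x)-u_0(x')|\le C\,\|x-x'\|^{2/3}\|x+x'\|^{2/3}.
\end{equation}
Along a complex line in $X$, the function $[x,x](b)$ is a polynomial
of one variable for almost every $b$. By Fubini's theorem, $u_0$ has
the sub-mean value property on that line. So $u_0$ is continuous and
plurisubharmonic. Clearly $u_0(0)=0$, and $u_0=-1$ on $K$ by
\eqref{eq:one}.

Let $Y=\ell^{4/3}(X)$, which is separable and uniformly convex. For
$y=(y_k)\in Y$ put
$$
u(y)=\sum_{k=1}^\infty u_0(y_k).
$$
By \eqref{eq:holder} we have $|u_0(x)|\le C\|x\|^{4/3}$, so the series
converges uniformly on compact sets. By the Cauchy--Schwarz
inequality, $u$ satisfies \eqref{eq:holder} on $Y$. Thus $u$ is
continuous and plurisubharmonic, and $u(0)=0$.

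We first prove (a). Let $F$ be holomorphic on $\Omega$. It has the
Hartogs expansion
\begin{equation} \label{eq:hartogs}
F(y,\zeta)=\sum_{j=0}^\infty h_j(y)\zeta^j,\qquad
h_j(y)=\frac1{j!}\frac{\partial^jF}{\partial\zeta^j}(y,0),
\end{equation}
and the $h_j$ are entire functions on $Y$.

Fix $a=(a_k)\in Y$ and $r>0$. Since $a_k\to0$, there is $k_0$ such
that
$$
u_0(a_k+x)\le u_0(a_k)-\tfrac12\qquad(k>k_0,\ x\in K).
$$
Place copies of $\mu$ in the coordinates $k_0+1,\dots,k_0+N$ of $Y$,
and let $\nu$ be their convolution. By Proposition \ref{P:mean}, it
is a mean value measure. On $a+\supp\nu$ we have $u\le u(a)-N/2$.
Choose $N$ so large that $u(a)-N/2<-\log r$. Then
$$
(a+\supp\nu)\times\{|\zeta|\le r\}
$$
is a compact subset of $\Omega$. So there are $\epsilon>0$ and
$A<\infty$ such that $F(y+x,\zeta)$ is defined, and has modulus at
most $A$, whenever $\|y-a\|<\epsilon$, $x\in\supp\nu$ and
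$|\zeta|\le r$. Cauchy's estimates give $|h_j(y+x)|\le Ar^{-j}$, and
then \eqref{eq:mean} gives
\begin{equation} \label{eq:coeff}
|h_j(y)|\le Ar^{-j}\qquad(\|y-a\|<\epsilon,\ j\ge0).
\end{equation}
Since $a$ and $r$ were arbitrary, the series \eqref{eq:hartogs}
converges uniformly in a neighborhood of each point of $Y\times\CC$.
Its sum is the required entire function.

We now prove (b). Let $\nu$ be the copy of $\mu$ in the first
coordinate of $Y$. Then $u=-1$ on $\supp\nu$. Choose $0<\delta<1/4$
such that $u<-\log2$ on $a+\supp\nu$ whenever $\|a\|<\delta$. For
such $a$, the set $(a+\supp\nu)\times\{|\zeta|\le2\}$ is a compact
subset of $\Omega'$.

If $F$ is holomorphic on $\Omega'$, the coefficients $h_j$ are
holomorphic on $\{\|y\|<2\}$. For $\|y\|<\delta$ this set contains
the ball of radius $7/4$ centered at $y$, so \eqref{eq:mean} applies.
As above, we obtain \eqref{eq:coeff} with $r=2$ near every $a$ with
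$\|a\|<\delta$. Hence \eqref{eq:hartogs} extends $F$ to
$\{\|y\|<\delta,\ |\zeta|<2\}$. This neighborhood of $(0,1)$ does not
depend on $F$. \qed

\section{Strongly Pseudoconvex Domains without Peak Functions}

\subsection{Almost pluriharmonic functions}
In Hilbert space we replace the single measure $\mu$ by a sequence of
measures that reproduce polynomials of higher and higher degree. We
use sums of a nearly holomorphic function of one coordinate. Such
sums occur in the examples of Coeur\'e and Lempert [LEM, Section 9],
and the factor $|y|^{i\tau}$ occurs in Kalton [KAL].

\begin{lemma} \label{L:V}
Let $m\ge4$ be even. There is a constant $C_m$ with the following
property. For every $\epsilon>0$ and $n\ge1$ there are a finite
dimensional Hilbert space $E$, a real $C^\infty$ function $V$ on $E$,
and a finitely supported probability measure $\nu$ on the unit sphere
of $E$, such that
\begin{itemize}
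\item[(a)] $\|d^jV(x)\|\le C_m\|x\|^{m-j}$ for $0\le j\le m$;
\item[(b)] $|\partial\bar\partial V(x;\eta,\eta)|\le\epsilon\|\eta\|^2$
for $\|x\|\le1$;
\item[(c)] $V(x/2)\le-2^{-m-1}$ for $x\in\supp\nu$;
\item[(d)] $\int P\,d\nu=P(0)$ for all polynomials of degree at most
$n$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix an odd integer $L>\max\{m,n\}$, and let
$\Pi=\{2\pi j/L:0\le j<L\}$. The sum
$\sum_{\alpha\in\Pi}\cos^m(\theta-\alpha)$ is a trigonometric
polynomial of degree less than $L$ with period $2\pi/L$, so it is a
positive constant $\varkappa^{-m}$. Define $A:\CC^2\to\CC^\Pi$ by
$$
(Ax)_\alpha=\varkappa\,(x_1\cos\alpha+x_2\sin\alpha).
$$
Then $\|Ax\|_m=\|x\|$ for real $x$, where $\|\cdot\|_m$ is the
$\ell^m$ norm. For $x=x'+ix''$ with $x',x''$ real,
$$
\|Ax\|_m^2=\|(Ax')^2+(Ax'')^2\|_{m/2}\le\|x'\|^2+\|x''\|^2=\|x\|^2 .
$$
Let $E$ be the Hilbert tensor power $(\CC^2)^{\otimes N}$, and let
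$A_N=A^{\otimes N}$. The usual tensorization argument (see [BEC])
gives
\begin{equation} \label{eq:tensor}
\|A_Nx\|_m\le\|x\|\qquad(x\in E).
\end{equation}
Indeed, write $x=(x_1,x_2)$ with $x_i\in(\CC^2)^{\otimes(N-1)}$. The
bound for $A$ and the triangle inequality in $\ell^{m/2}$ yield
$$
\|A_Nx\|_m^2\le\big\||A_{N-1}x_1|^2+|A_{N-1}x_2|^2\big\|_{m/2}
\le\|A_{N-1}x_1\|_m^2+\|A_{N-1}x_2\|_m^2,
$$
and \eqref{eq:tensor} follows by induction.

For $0<\tau\le1$ and $\delta\ge0$ put
$$
\varphi_\delta(y)=y^m(|y|^2+\delta)^{i\tau/2},\qquad
U_\delta(x)=\sum_{\alpha\in\Pi^N}\varphi_\delta\big((A_Nx)_\alpha\big),
$$
where $\varphi_0(0)=0$. We shall take $V=\re U_\delta$ with
$\delta>0$. The real derivatives of order $j\ge1$ of
$(|y|^2+\delta)^{i\tau/2}$ are $O(\tau|y|^{-j})$, uniformly in $\tau$
and $\delta$. Hence, with constants depending only on $m$,
$$
d^j\varphi_\delta(y)=O(|y|^{m-j})\quad(0\le j\le m),\qquad
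\frac{\partial^2\varphi_\delta}{\partial y\,\partial\bar y}
=O(\tau|y|^{m-2}).
$$
H\"older's inequality and \eqref{eq:tensor} now give (a). They also
give (b) once $\tau$ is small enough, independently of $N$ and
$\delta$.

Let $\xi(\theta)=(\cos\theta,\sin\theta)$ and
$y_\alpha(\theta)=(A\xi(\theta))_\alpha=\varkappa\cos(\theta-\alpha)$.
Consider the continuous function
$$
S(\theta)=\sum_{\alpha\in\Pi}y_\alpha(\theta)^m\log|y_\alpha(\theta)|.
$$
Since $L$ is odd, exactly one $y_\alpha$ vanishes at $\theta=\pi/2$.
The corresponding term is not $C^m$ there, while the other terms are
analytic. So $S$ is not constant. Choose $\beta>0$ such that the
range of $\beta S$ is an interval of length at least $2\pi$. For each
$t\in\Pi$ choose $\theta_t$ with $e^{i(mt+\beta S(\theta_t))}=-1$.
Let $\nu$ be the distribution of
$$
x=e^{it}\,\xi(\theta_t+\alpha_1)\otimes\dots\otimes
\xi(\theta_t+\alpha_N),
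$$
where $t,\alpha_1,\dots,\alpha_N$ are independent and uniformly
distributed on $\Pi$.

Set $\tau=\beta/N$. Adding an element of $\Pi$ to $\theta$ only
permutes the numbers $y_\alpha(\theta)$. So, for $x$ as above,
\begin{align*}
U_0(x/2)&=2^{-m-i\tau}e^{imt}\Big(\sum_{\alpha\in\Pi}
y_\alpha(\theta_t)^m|y_\alpha(\theta_t)|^{i\tau}\Big)^N\\
&=2^{-m-i\tau}e^{imt}\big(1+i\tau S(\theta_t)+O(\tau^2)\big)^N .
\end{align*}
This tends to $-2^{-m}$ as $N\to\infty$, for each of the $L$ values
of $t$. Taking first $N$ large and then $\delta>0$ small, we obtain
(b) and (c).

Finally, let $P$ be homogeneous of degree $j$ with $1\le j\le n$. The
function $P(\xi(\vartheta_1)\otimes\dots\otimes\xi(\vartheta_N))$ is
a trigonometric polynomial of degree less than $L$ in each variable.
Its average over $\vartheta_i\in\theta_t+\Pi$ therefore equals its
mean over the torus, which does not depend on $t$. The average of
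$e^{ijt}$ over $t\in\Pi$ is zero. This proves (d).
\end{proof}

\subsection{Proof of Theorem \ref{T:hilbert}}
Fix an even integer $m\ge\max\{k,4\}$, and put
$\Lambda=2^{m+1}\log8$. For each $n\ge1$ take $E_n$, $V_n$ and
$\nu_n$ from Lemma \ref{L:V}, with $\epsilon=1/(2\Lambda)$. Let
$\chi$ be a smooth real function equal to $0$ on $(-\infty,1]$ and to
$1$ on $[4,\infty)$. For $0<r\le1/4$ put
$$
\psi_n(x)=\Lambda\,\chi(\|x\|^2/r^2)\,V_n(x)\qquad(x\in E_n).
$$
By Lemma \ref{L:V}(a), $\|d^2\psi_n(x)\|=O(r^{m-2})$ for $\|x\|\le2r$,
uniformly in $n$. Fix $r$ so small that this is at most $1/2$. With
Lemma \ref{L:V}(b), we get
$|\partial\bar\partial\psi_n(x;\eta,\eta)|\le\frac12\|\eta\|^2$ for
all $\|x\|\le1$.

Let $\cH'$ be the orthogonal sum of the $E_n$, and identify $\cH$
with $\cH'\oplus\CC$. Define
$$
\psi(z)=\sum_n\psi_n(z_n),\qquad
\rho(z,\zeta)=|\zeta|^2e^{\psi(z)}+\|z\|^2-1,
$$
and put $D=\{\rho<0\}$, $p=(0,1)$ and $W=\{\|z\|<r,\ |\zeta|<2\}$.

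We first check (a). Each $\psi_n$ vanishes for $\|x\|\le r$, and
$z_n\to0$ for each $z$. So the sum is locally finite, and $\psi$ is
$C^\infty$. At most $\|z\|^2/r^2$ terms contribute to any derivative
at $z$. Hence the derivatives of order at most $m$, including $\psi$
itself, are bounded on bounded sets. In particular $D$ is bounded. It
is connected, being a union of discs centered on the unit ball of
$\cH'$.

On $\overline D$ we have $\|z\|\le1$ and $|\zeta|^2e^\psi\le1$. The
Levi form of $\rho$ on a vector $(\eta,\eta_0)\in\cH'\oplus\CC$ is
\begin{multline*}
e^\psi|\eta_0+\zeta\,\partial\psi(z;\eta)|^2
+|\zeta|^2e^\psi\,\partial\bar\partial\psi(z;\eta,\eta)+\|\eta\|^2\\
\ge e^\psi|\eta_0+\zeta\,\partial\psi(z;\eta)|^2+\tfrac12\|\eta\|^2 .
\end{multline*}
Since $\psi$, $\partial\psi$ and $\zeta$ are bounded on $\overline D$,
this is at least $c(\|\eta\|^2+|\eta_0|^2)$ for some $c>0$. On
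$\{\rho=0\}$, the differential $d\rho$ takes the value $2$ on the
uniformly bounded vector $(z,(1-\frac12d\psi(z;z))\zeta)$. This
proves (a).

Next we prove (b). Since $\psi(z)=0$ for $\|z\|<r$, we have
$D\cap W=\BB\cap W$. Let $F=\sum h_j(z)\zeta^j$ be holomorphic on
$D$, with $|F|\le1$. By Cauchy's estimates, each $h_j$ is bounded on
$\{\|z\|\le7/8\}$.

Let $\|z\|<r$, and suppose that only finitely many components of $z$
are nonzero. For large $n$ and $x\in\supp\nu_n$ we have
$$
\|z+x/2\|^2\le\tfrac5{16},\qquad
\psi(z+x/2)=\Lambda V_n(x/2)\le-\log8 .
$$
So $(z+x/2,\zeta)\in D$ for $|\zeta|\le2$, and therefore
$|h_j(z+x/2)|\le2^{-j}$. The function $x\mapsto h_j(z+x/2)$ is
bounded on the ball of radius $5/4$ in $\cH'$. On the unit sphere it
differs from its Taylor polynomial of degree $n$ by $O((4/5)^n)$. By
Lemma \ref{L:V}(d),
$$
|h_j(z)|=\lim_{n\to\infty}\Big|\int h_j(z+x/2)\,d\nu_n(x)\Big|
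\le2^{-j}.
$$
By continuity this bound holds for all $\|z\|<r$. The series thus
extends $F$ to $W$, where $|F|\le(1-|\zeta|/2)^{-1}$. Applying this
estimate to the powers of $F$ and taking roots, we obtain $|F|\le1$
on $W$.

Finally we prove (c). The extension of a peak function would attain
its maximum modulus at the interior point $p$ of the domain
$D\cup W$. It would then be constant, which is impossible.

Let $f$ be a biholomorphism of $D$ with $f(a)=0$ and
$s\BB\subset f(D)\subset\BB$. Apply (b) and Cauchy's estimates to
$\langle f,e\rangle$, for unit vectors $e$. This gives
$\|df(a)\|\le C$ for $a$ near $p$, with $C$ independent of $a$ and
$f$. For a unit vector $e$, the disc $g(\zeta)=f^{-1}(s\zeta e)$,
$|\zeta|<1$, therefore satisfies $\|g'(0)\|\ge s/C$. By (a), the
function $\rho\circ g-c\|g\|^2$ is subharmonic. The mean of $\|g\|^2$
over $|\zeta|=t$ is at least $\|a\|^2+t^2\|g'(0)\|^2$. Since
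$\rho\circ g<0$, letting $t\to1$ gives $c\|g'(0)\|^2\le|\rho(a)|$.
Hence $s^2\le C^2|\rho(a)|/c$, and this tends to $0$ as $a\to p$. \qed

\section{Concluding Remarks}

In $\CC^n$, Bremermann's theorem approximates every continuous
plurisubharmonic function, on compact sets, by maxima of functions
$c\log|h|$ with $c>0$ and $h$ entire. Accordingly, polynomial hulls
and plurisubharmonic hulls coincide. Our construction shows that both
statements fail in separable Banach spaces.

\begin{corollary}
The origin lies in the polynomial hull of the compact set
$K\subset X$, but not in its hull with respect to continuous
plurisubharmonic functions. Moreover, if $h$ is entire on $Y$ and
$c\log|h|\le u$ for some $c>0$, then $h\equiv0$.
\end{corollary}

\begin{proof}
The first assertion follows from Proposition \ref{P:mean}, since
$u_0(0)=0$ and $u_0=-1$ on $K$. For the second, use the measures
$\nu$ from the proof of Theorem \ref{T:main}(a). By \eqref{eq:mean},
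they give $c\log|h(a)|\le u(a)-N/2$ for every $a$ and every $N$.
\end{proof}

By Noverraz's theorem, the space $Y$ fails the bounded approximation
property. Section 3 thus contains a construction of a separable space
without a basis that does not rely on the earlier examples.

Smoothness enters the two theorems in a similar way. The proof of
Proposition \ref{P:mean} uses the second derivatives of polynomials,
whereas for $u$ we have only a H\"older estimate. In Theorem
\ref{T:hilbert}, the domain depends on the number of derivatives that
are required to be bounded. We do not know whether these restrictions
are necessary.

\begin{problem}
Is every pseudoconvex domain with $C^2$ boundary in a separable
Banach space a domain of holomorphy? Does a bounded domain in $\cH$
have a holomorphic peak function at every boundary point if its
defining function satisfies Theorem \ref{T:hilbert}(a) for all $k$
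simultaneously?
\end{problem}

\end{document}
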